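\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Optimal transport and almost sure scattering]{An optimal transport Morawetz inequality and almost sure scattering for the nonradial energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure global well-posedness and scattering for the defocusing cubic Schr\"odinger equation on $\R^4$, for the standard Wiener randomization of an arbitrary $f\in H^s$, $s>3/4$. Earlier large data results required either a radial $f$ or a stronger randomization. The main tool is a new a priori estimate for defocusing NLS, valid in every dimension. It is a Morawetz inequality whose weight is the optimal transport potential of $|u(t)|^2$. A scale-invariant version gives a short proof of finite energy scattering for the energy-critical equation in dimensions three and four, with spacetime bounds of exponential type in place of the known tower-type bounds.
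\end{abstract}
\maketitle

\section{Introduction}

We study the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^mu,\qquad (t,x)\in\R\times\R^d,
\end{equation}
with conserved energy $\int\frac12|\nabla u|^2+\frac1{m+2}|u|^{m+2}$. It is energy-critical when $m=4/(d-2)$. In that case all finite energy solutions scatter, by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} for $d=3$ and Ryckman--Visan \cite{RV} for $d=4$. Below $H^1$ the equation is ill-posed \cite{CCT}. A central question of the random data theory is whether typical large data below $H^1$ nevertheless scatter.

The standard model of typical data is the \emph{Wiener randomization} \cite{BOP,LM},
\begin{equation}\label{wiener}
f^\omega=\sum_{k\in\Z^4}X_k(\omega)\,\vartheta(D-k)f .
\end{equation}
Here $\vartheta\in C_c^\infty(\R^4)$ satisfies $\sum_k\vartheta(\cdot-k)=1$. The $X_k$ are independent and have mean zero, and $\sup_k\mathbb E|X_k|^\beta<\infty$ for every $\beta<\infty$.

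\subsection*{Previous results} For $d=4$, $m=2$ and $f\in H^s$, the following is known.
\begin{itemize}
\item For \eqref{wiener}, local solutions exist almost surely if $s>3/5$ (B\'enyi--Oh--Pocovnicu \cite{BOP}), $s>1/3$ (Dodson--L\"uhrmann--Mendelson \cite{DLM}), and $s>1/4$ (Casteras--F\"oldes--Uraltsev \cite{CFU}).
\item For \eqref{wiener} with \emph{radial} $f$, almost sure scattering holds if $s>5/6$ (Killip--Murphy--Visan \cite{KMV}), and indeed if $s>1/2$ \cite{DLM}.
\item For nonradial $f$, almost sure scattering has been obtained by \emph{changing the randomization}. Spitz \cite{Sp} introduced two randomizations. The first also randomizes the angular variable and gives local solutions for $s>1/7$. The second randomizes in physical space as well and gives scattering for $s>5/7$. Shen--Soffer--Wu \cite{SSW} reach every $s\in\R$ by using frequency cubes of side $|\xi|^{-a}$, where $a=a(s)>10$.
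\end{itemize}
In each of these scattering results the free evolution gains enough regularity to have a full derivative in some $L^q_tL^\infty_x$. For \eqref{wiener} there is no such gain in general, as one sees by taking $f$ to be a lacunary sum of modulated bumps. To our knowledge, for \eqref{wiener} with general large $f\in H^s(\R^4)$, even almost sure global existence was open for every $s<1$.

\subsection*{New results}
\begin{thm}\label{main}
Let $d=4$, $m=2$ and $f\in H^s(\R^4)$. Assume that either
\begin{enumerate}
\item[(a)] $s>3/4$ and $f^\omega$ is the Wiener randomization \eqref{wiener}, or
\item[(b)] $s>4/7$ and $f^\omega$ is either of the two randomizations of \cite[\S1.5]{Sp}, with independent coefficients.
\end{enumerate}
Then almost surely the following holds for every $h\in H^1(\R^4)$. Equation \eqref{nls} has a unique solution $u\in C(\R;L^2\cap L^4)$ with $u(0)=f^\omega+h$. It satisfies $u\in L^6(\R\times\R^4)$ and $u-e^{it\Delta}f^\omega\in C(\R;H^1)$, and there are $v_\pm\in H^1$ such that
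\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}(f^\omega+v_\pm)\|_{H^1}=0 .
\]
For fixed $h$, the random variable $\sup_t\|u(t)-e^{it\Delta}f^\omega\|_{H^1}$ has finite moments of all orders.
\end{thm}

Part (a) is the main result. Part (b) lowers Spitz's threshold from $5/7$ to $4/7$ and removes the need to randomize in physical space. We do not claim that $3/4$ is optimal. In particular, we do not reach the range $s>1/2$ known for radial $f$.

The proof rests on the following a priori estimate.

\begin{thm}\label{mor}
Let $d\ge1$ and $m>0$. Let $u\in C(I;H^1\cap L^{m+2})$ be a solution of \eqref{nls} obeying the local conservation laws \eqref{laws} in the sense of distributions, as every smooth solution does. Then
\begin{equation}\label{OT}
\int_I\int_{\R^d}|u|^{m+2+\frac2d}\,dx\,dt\le C(d,m)\,\|u\|_{L^\infty_tL^2_x}^{2/d}\,\sup_{t\in I}\|u(t)\|_{\dot B^{1/2}_{2,1}}^2 .
\end{equation}
\end{thm}

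Recall that $\|u\|_{\dot B^{1/2}_{2,1}}^2\lesssim\|u\|_2\|\nabla u\|_2$. To see what \eqref{OT} gains, consider a bubble of unit energy and size $1/N$ in the energy-critical case. The Lin--Strauss inequality sees it strongly only near one fixed point, which is why radial symmetry has been needed. The interaction Morawetz inequality is translation invariant, but the bubble contributes only $1/N$ per unit time to it. The bubble contributes $N^{1-2/d}$ per unit time to \eqref{OT}, wherever it is.

This also has a deterministic consequence.

\begin{thm}\label{expo}
Let $d\in\{3,4\}$ and $m=4/(d-2)$. Every $\dot H^1$ solution of \eqref{nls} with energy at most $E$, where $E\ge2$, is global and satisfies
\[
\|u\|_{L^{2(d+2)/(d-2)}(\R\times\R^d)}\le\exp(E^C)
\]
with an absolute constant $C$.
\end{thm}

The bounds in \cite{CKSTT,RV} are of tower type. As far as we know, a bound of exponential type was available only for radial data, by Tao \cite{Tao}. Our proof uses neither induction on energy nor concentration compactness.

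\subsection*{Origin of the ideas}
Inequality \eqref{OT} is a quantum analogue of Serre's bound on $\iint\rho^{1/d}p$ for a compressible gas \cite{Se}. Serre's argument needs a positive semidefinite stress tensor, and that of NLS is not positive. We instead differentiate in time the squared Wasserstein distance from $|u(t)|^2$ to a uniform density. The convective term has a good sign, reflecting the semiconcavity of that squared distance \cite{AGS}. The main observation is that the quantum pressure has a good sign too. That computation is related to Caffarelli's contraction theorem \cite{Ca} and to its integral form due to Kolesnikov \cite{Ko}. For $d=1$, \eqref{OT} is essentially the inequality of \cite{CGT,PV}.

Given the new inequality, the proof of Theorem \ref{expo} follows the radial arguments of Bourgain \cite{B99} and Tao \cite{Tao}. The proof of Theorem \ref{main} uses the energy and perturbation scheme of \cite{KMV,DLM,Sp}, a high-low splitting as in \cite{B98,SSW}, and a dyadic decomposition of the Duhamel integral as in \cite{KT,Fo}.

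\subsection*{Notation and standard facts}
The multiplier $P_{\le N}$ has symbol $\varphi(\xi/N)$, where $\varphi$ is smooth, real and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. We put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $g=|u|^mu$.

For $d\geq 3$ let $S=L^\infty_tL^2_x\cap L^2_tL^{2d/(d-2)}_x$. We use the Strichartz estimates, including the endpoint \cite{KT}. For $d=4$ we have $S\subset L^3_{t,x}$ and
\[
\|w\|_S\lesssim\|w(t_0)\|_2+\|(i\partial_t+\Delta)w\|_{L^1_tL^2_x+L^{3/2}_{t,x}+L^2_tL^{4/3}_x}.
\]
A \emph{smooth} solution lies in $C^1(I;H^n)$ for all $n$. For the energy-critical equation with $d=3,4$ we use the standard local and stability theory \cite{CKSTT,RV,KV}. Data in $H^\infty$ give a smooth solution, which continues as long as its $L^{2(d+2)/(d-2)}_{t,x}$ norm stays finite. A bound on this norm in terms of the energy extends from smooth solutions to all $\dot H^1$ solutions.

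\section{The transport inequality}

For a solution of \eqref{nls} put
\[
\rho=|u|^2,\qquad J=2\Im(\bar u\nabla u),\qquad p=\tfrac{2m}{m+2}|u|^{m+2},\qquad T=4\Re(\nabla\bar u\otimes\nabla u)+p\,\Id .
\]
The local conservation laws of mass and momentum are
\begin{equation}\label{laws}
\partial_t\rho+\dv J=0,\qquad \partial_tJ+\dv(T-D^2\rho)=0 .
\end{equation}
Call a quadruple $(\rho,J,p,T)$ \emph{admissible} if $p\ge0$, $T$ is symmetric, and
\begin{equation}\label{adm}
(T-p\,\Id)\xi\cdot\xi+2\lambda J\cdot\xi+2\nu\nabla\rho\cdot\xi+(\lambda^2+\nu^2)\rho\ge0
\qquad(\xi\in\R^d,\ \lambda,\nu\in\R).
\end{equation}
The quadruple of a solution is admissible, since the left side is then $|2\xi\cdot\nabla u+(\nu+i\lambda)u|^2$. Condition \eqref{adm} is linear in the quadruple. It is therefore preserved by sums, by periodization, by convolution with a nonnegative kernel, and by adding a positive constant to $\rho$. Where $\rho>0$, minimizing in $\lambda,\nu$ shows that it is equivalent to
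\begin{equation}\label{adm2}
T\ge p\,\Id+\frac{J\otimes J+\nabla\rho\otimes\nabla\rho}{\rho}.
\end{equation}

Let $\T_L=(\R/L\Z)^d$. We use the solvability of the periodic Monge--Amp\`ere equation (\cite{Li}; see also \cite{CL}). If $\rho\in C^\infty(\T_L)$ is positive with mean $\bar\rho$, there is a unique $\psi\in C^\infty(\T_L)$ of mean zero such that
\begin{equation}\label{MA}
A:=\Id+D^2\psi>0,\qquad \det A=\rho/\bar\rho .
\end{equation}
The cofactor matrix of a Hessian is divergence free. So the linearization of \eqref{MA} is $\dv(\cof A\,\nabla\,\cdot\,)$, which is invertible between H\"older spaces of mean zero functions. By the implicit function theorem, $\psi\in C^1(I;C^\infty)$ whenever $\rho\in C^1(I;C^\infty)$.

\begin{lem}\label{key}
Let $(\rho,J,p,T)$ be admissible on $I\times\T_L$, with $\rho>0$. Assume $\rho,J\in C^1(I;C^\infty)$, $p,T,\Phi\in C(I;C^\infty)$, and
\[
\partial_t\rho+\dv J=0,\qquad \partial_tJ+\dv(T-D^2\rho)=\Phi .
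\]
Let $\psi(t)$ solve \eqref{MA}. Then, with all integrals over $\T_L$,
\[
\frac{d}{dt}\int\nabla\psi\cdot J\ \ge\ d\int p\,(\rho/\bar\rho)^{1/d}-\int\tr T+\int\nabla\psi\cdot\Phi .
\]
\end{lem}

\begin{proof}
The mean $\bar\rho$ is constant in time, and $\rho A^{-1}=\bar\rho\cof A$ is divergence free. Integrating by parts and using $\int\Delta\rho=0$, we get
\[
\frac d{dt}\int\nabla\psi\cdot J=\int\nabla\psi_t\cdot J+\int A:(T-D^2\rho)-\int\tr T+\int\nabla\psi\cdot\Phi .
\]
We have $\rho^{-1}\nabla\rho\otimes\nabla\rho-D^2\rho=-\rho D^2\log\rho$. By \eqref{adm2} and $A>0$, the sum of the first two terms on the right is therefore at least $\int p\tr A+\mathcal K+\mathcal Q$, where
\[
\mathcal K=\int\frac{AJ\cdot J}{\rho}+\int\nabla\psi_t\cdot J,\qquad
\mathcal Q=-\int\rho\,A:D^2\log\rho .
\]
Since $\tr A\ge d(\det A)^{1/d}$, it suffices to show that $\mathcal K\ge0$ and $\mathcal Q\ge0$.

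Differentiating \eqref{MA} in time gives $\dv(\rho A^{-1}\nabla\psi_t)=\partial_t\rho=-\dv J$. Testing with $\psi_t$, we get $\int\rho A^{-1}\nabla\psi_t\cdot\nabla\psi_t=-\int J\cdot\nabla\psi_t$. Hence
\[
\mathcal K=\int\rho^{-1}\big|A^{1/2}J+\rho A^{-1/2}\nabla\psi_t\big|^2\ge0 .
\]

Write $A^{-1}=(A^{ab})$ and sum over repeated indices. Differentiate $\log\rho=\log\bar\rho+\log\det A$ twice, and use $\partial_{ij}A_{ab}=\partial_{ijab}\psi=\partial_{ab}A_{ij}$. This gives
\[
\partial_{ij}\log\rho=A^{ab}\partial_{ab}A_{ij}-\Gamma_{ij},\qquad
\Gamma_{ij}=\tr(A^{-1}\partial_iA\,A^{-1}\partial_jA).
\]
The matrix $\Gamma$ is positive semidefinite, being the Gram matrix of the symmetric matrices $A^{-1/2}\partial_iA\,A^{-1/2}$. Since $\partial_a(\rho A^{ab})=0$, an integration by parts yields
\[
\mathcal Q=\int\rho\,A^{ab}\,\partial_aA_{ij}\,\partial_bA_{ij}+\int\rho\,A:\Gamma\ \ge0 .\qedhere
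\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mor}]
We may assume that $I$ is compact and that the conserved mass $M=\|u\|_2^2$ is positive. Let $\zeta\in C_c^\infty$ be an even probability density. Convolve $(\rho,J,p,T)$ with $\zeta$, periodize over $L\Z^d$, and add $L^{-d-1}$ to the density. Lemma \ref{key} applies to the result, with $\Phi=0$ and mean density $L^{-d}(M+1/L)$. The new density dominates $\rho*\zeta$ on $\R^d$. Integrate in time, unfold the periodization, and divide by $L$:
\begin{equation}\label{unf}
\frac{d}{(M+1/L)^{1/d}}\int_I\!\int_{\R^d}(p*\zeta)(\rho*\zeta)^{1/d}
\le\frac1L\int_I\!\int_{\R^d}\tr T+\sum_{t\in\partial I}\Big|\int_{\R^d}b(t)\cdot J(t)\Big| ,
\end{equation}
where $b=L^{-1}\nabla\psi*\zeta$.

Fix $t\in\partial I$ and an index $j$, and let $x'$ denote the variables other than $x_j$. As a function of $x_j$, the component $b_j$ is $L$-periodic with mean zero, and $\partial_jb_j\ge-1/L$ because $A>0$. So its variation over a period is at most $2$, and $|b_j|\le2$. Let $\tilde b=\chi(x_j/L)b_j$, where $\chi\in C_c^\infty(\R)$ is fixed and equals $1$ near $0$. Then
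\[
\|\tilde b\|_\infty+\sup_{x'}\int|\partial_j\tilde b|\,dx_j\lesssim1 .
\]
Also $\int(b_j-\tilde b)J_j\to0$ as $L\to\infty$, since $J(t)\in L^1$.

We have $|\int\tilde bJ_j|=|B(u,u)|$, where
\[
B(v,w)=\int\tilde b\,(\bar v\,\partial_jw-w\,\partial_j\bar v)=-2\int\tilde b\,w\,\partial_j\bar v-\int(\partial_j\tilde b)\,\bar vw .
\]
Since $\int\sup_{x_j}|v|^2dx'\le2\|v\|_2\|\partial_jv\|_2$, the second expression gives, for dyadic $K\le N$,
\[
|B(P_Nu,P_Ku)|=|B(P_Ku,P_Nu)|\lesssim(KN)^{1/2}\|P_Ku\|_2\|P_Nu\|_2 .
\]
Thus $|B(u,u)|\lesssim\|u\|^2_{\dot B^{1/2}_{2,1}}$, uniformly in $L$ and $\zeta$. Let $L\to\infty$ in \eqref{unf}. Then let $\zeta$ tend to the Dirac mass and apply Fatou's lemma.
\end{proof}

\section{Exponential bounds for finite energy solutions}

In this section $d\in\{3,4\}$ and
\[
m=\frac4{d-2},\qquad r=\frac{2d}{d-2},\qquad q=\frac{2(d+2)}{d-2},\qquad \alpha=\frac{d+2}{2d}<1 .
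\]
Let $u$ be a smooth solution on a compact interval $[t_-,t_+]$, with energy at most $E$, where $E\ge2$. The absolute constant $C$ may change from line to line.

We first remove the mass from \eqref{OT}. The device is to add an auxiliary fluid that cancels the low frequencies of $\rho$.

\begin{prop}\label{loc}
For every interval $I\subset[t_-,t_+]$,
\[
\int_I\int_{\R^d}|u|^{r+2/d}\,dx\,dt\le E^C|I|^\alpha .
\]
\end{prop}

\begin{proof}
By scaling we may take $|I|=1$. Let $d'=d/(d-1)$. By Sobolev and H\"older,
\begin{equation}\label{bds}
\|T\|_1+\|J\|_{d'}+\|\nabla\rho\|_{d'}+\|\rho\|_{r/2}\le E^C .
\end{equation}
As $t$ varies, these four functions stay in a compact subset of $W^{d+1,1}(\R^d)$. So the sum of their sup norms over the unit cubes outside $[-L/2,L/2]^d$ tends to zero as $L\to\infty$, uniformly in $t$. Fix an even integer $L\ge4$ so large that the periodizations also satisfy \eqref{bds}, on $\T_L$. From now on $\rho,J,p,T$ denote the periodizations.

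Fix an even smooth probability density $\zeta$ supported in the unit ball. Let $\gamma=1+\sup_{t,x}\rho*\zeta\le E^C$, and define
\[
\rho'=\gamma-\rho*\zeta\ge1,\qquad J'=-J*\zeta,\qquad T'=\frac{J'\otimes J'+\nabla\rho'\otimes\nabla\rho'}{\rho'} .
\]
By \eqref{adm2}, $(\rho',J',0,T')$ is admissible. So Lemma \ref{key} applies to $(\rho+\rho',J+J',p,T+T')$, with mean density $\gamma$ and $\Phi=\dv(T*\zeta+T')$. By \eqref{bds} and Young's inequality, $J'$, $\nabla\rho'$, $T*\zeta$ and their first derivatives are bounded by $E^C$ in $L^2\cap L^\infty$. Hence
\[
\|T'\|_1+\|\Phi\|_2\le E^C .
\]

It remains to bound the potential $\psi$. We have
\[
\det A-1=\gamma^{-1}(\rho-\rho*\zeta)=\gamma^{-1}\dv Y,\qquad Y(x)=\int_0^1\!\!\int\zeta(y)\,y\,\rho(x-\theta y)\,dy\,d\theta .
\]
Clearly $\|Y\|_{r/2}\le\|\rho\|_{r/2}$. Since $\int y\,\zeta(y)\,dy=0$, also $\|Y\|_{d'}\le\|\nabla\rho\|_{d'}$. As $d'\le2\le r/2$, this gives $\|Y\|_2\le E^C$.

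Put $A_\theta=\Id+\theta D^2\psi$. Then $A_\theta\ge(1-\theta)\Id$, so $\cof A_\theta\ge(1-\theta)^{d-1}\Id$. Moreover $\det A-1=\int_0^1\dv(\cof A_\theta\nabla\psi)\,d\theta$. Therefore
\[
\frac1d\|\nabla\psi\|_2^2\le-\int\psi\,(\det A-1)=\gamma^{-1}\int Y\cdot\nabla\psi ,
\]
and $\|\nabla\psi\|_2\le E^C$. A convex function $\phi$ satisfies $|\nabla\phi(x_0)|\lesssim\|\nabla\phi\|_{L^1(B(x_0,1))}$. Applying this to $\psi+|x-x_0|^2/2$ gives $\|\nabla\psi\|_\infty\le E^C$, and hence $\|\nabla\psi\|_d\le E^C$.

Thus $|\int\nabla\psi\cdot(J+J')|$, $|\int\nabla\psi\cdot\Phi|$ and $\int\tr(T+T')$ are all at most $E^C$. Integrating Lemma \ref{key} over $I$ gives $\int_I\int_{\T_L}p\rho^{1/d}\le E^C$. Unfolding the periodization completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expo}]
It suffices to bound the norm of $u$ in $L^q([t_-,t_+]\times\R^d)$. We write $L^q(I)$ for $L^q(I\times\R^d)$.

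\emph{Step 1: subdivision.} Let $c>0$ be a small absolute constant. We have $\|w\|_{L^q_{t,x}}\lesssim\|\nabla w\|_S$ and $\|\nabla g\|_{L_{t,x}^{2(d+2)/(d+4)}}\lesssim\|u\|_{L^q_{t,x}}^m\|\nabla u\|_S$. Since $m\ge2$, the Strichartz estimates give a number $\eta=E^{-C}$ with the following property. If $\|u\|_{L^q(I)}\le\eta$ and $t_0\in I$, then $\|\nabla u\|_{S(I)}\lesssim E^{1/2}$ and
\begin{equation}\label{lin}
\|u-e^{i(t-t_0)\Delta}u(t_0)\|_{L^q(I)}\le CE^{1/2}\eta^m\le c\eta .
\end{equation}
Divide $[t_-,t_+]$ into consecutive intervals $I_j$ with $\|u\|_{L^q(I_j)}=\eta$, except that the last norm may be smaller. Let $u_\pm=e^{i(t-t_\pm)\Delta}u(t_\pm)$. Call $I_j$ \emph{good} if it is not the last interval and $\|u_\pm\|_{L^q(I_j)}\le c\eta$ for both signs. By Strichartz, all but $E^C$ of the intervals are good.

\emph{Step 2: concentration.} We claim that for each good $I_j$ there is a point $x_j$ such that
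\begin{equation}\label{bub}
\int_{|x-x_j|\le E^CD|I_j|^{1/2}}|u(t)|^2dx\ge E^{-C}|I_j|\qquad\text{if }D\ge1\text{ and }\dist(t,I_j)\le D|I_j| .
\end{equation}
By scaling, translation and time reversal, we may assume that $I_j=[0,1]$ and $\|u\|_{L^q([1/2,1])}\ge\eta/2$. Set
\[
w(t)=e^{it\Delta}u(0)-u_-(t)=-i\int_{t_-}^0e^{i(t-t')\Delta}g(t')\,dt' .
\]
Then $\|w(t)\|_r\le E^C$, and $\|u-w\|_{L^q([0,1])}\le2c\eta$ by \eqref{lin}. At each time,
\[
\|g(\cdot+y)-g\|_1\lesssim\|u\|_r^m\|u(\cdot+y)-u\|_{r/2}\le E^C|y|^{(d-2)/2},
\]
so $\|P_{>N}g\|_1\le E^CN^{-1/2}$ for $N\ge1$. Since $d/2>1$, the dispersive estimate gives $\|P_{>N}w(t)\|_\infty\le E^CN^{-1/2}$ for $t\in[1/2,1]$. Interpolating with $L^r$, we find $N=E^C$ with $\|P_{>N}w\|_{L^q([1/2,1])}\le c\eta$.

For small $c$ it follows that $\|P_{\le N}u(t_0)\|_q\ge\eta/4$ for some $t_0\in[1/2,1]$. Interpolating with $L^r$ again, $|P_{\le N}u(t_0,x_j)|\ge E^{-C}$ for some $x_j$. The kernel of $P_{\le N}$ decays rapidly and $\|u(t_0)\|_r\le E^C$. Hence $\|u(t_0)\|_{L^2(B(x_j,E^C))}\ge E^{-C}$. Finally, the first law in \eqref{laws} gives
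\[
\Big|\frac d{dt}\big\|\varphi\big((x-x_j)/R\big)u(t)\big\|_2\Big|\lesssim E^{1/2}/R .
\]
Taking $R=E^CD$ with $C$ large proves \eqref{bub}.

\emph{Step 3: counting.} By \eqref{bub} with $D=1$ and H\"older, each good $I_j$ satisfies $\int_{I_j}\int|u|^{r+2/d}\ge E^{-C}|I_j|^\alpha$. Call a union $I$ of consecutive good intervals a \emph{run}. By Proposition \ref{loc},
\[
|I|\le\max_{I_j\subset I}|I_j|^{1-\alpha}\sum_{I_j\subset I}|I_j|^\alpha\le E^C|I|^\alpha\max_{I_j\subset I}|I_j|^{1-\alpha}.
\]
So the longest $I_j$ in any run $I$ has length at least $\kappa|I|$, where $\kappa=E^{-C}$.

Suppose a run consists of at least $2^K-1$ intervals. Remove its longest interval, keep the side containing more intervals, and repeat. This produces nonempty runs $I^1\supset\dots\supset I^K$ with $|I^{k+1}|\le(1-\kappa)|I^k|$. Fix $t_*\in I^K$, and apply \eqref{bub} with $D=1/\kappa$ to the longest interval of each $I^k$. We obtain balls $B_k$ of radii $R_k=E^{C_1}|I^k|^{1/2}$, with $C_1$ a fixed constant, such that
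\[
R_k^{-2}\int_{B_k}|u(t_*)|^2\ge E^{-C}.
\]
Each range $[R/2,R]$ contains $O(1/\kappa)$ of the radii $R_k$.

On the other hand, Bernstein's inequality gives
\[
R^{-1}\|P_Nu\|_{L^2(B(x,R))}\lesssim\min\{(RN)^{-1},(RN)^{d/2-1}\}\|\nabla P_Nu\|_2 .
\]
By Schur's test,
\[
\sum_{R\in2^\Z}\sup_xR^{-2}\int_{B(x,R)}|u(t_*)|^2\lesssim E .
\]
Hence $K\le E^C$. There are at most $E^C$ maximal runs, so the total number of intervals is at most $\exp(E^C)$.
\end{proof}

\section{Estimates for rough free waves}

From now on $d=4$, $m=2$, and $N\in\{1,2,4,\dots\}$. We write $f_1=P_{\le1}f$, and $f_N=P_Nf$ for $N\ge2$. With $F_N=e^{it\Delta}f_N$, define
\[
a_N(f)=\|f_N\|_2+\|F_N\|_{L^\infty_{t,x}}+\|F_N\|_{L^2_tL^\infty_x}+N^{1/2}\sup_\phi\|F_N\,e^{it\Delta}\phi\|_{L^2_{t,x}} .
\]
The norms are over $\R\times\R^4$. The supremum is over all $\phi$ with $\|\phi\|_2\le1$ and Fourier support in $\{|\xi|\le N/4\}$. The seminorm $a_N$ is translation invariant, so Minkowski's inequality gives
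\begin{equation}\label{mult}
a_N(P_{\le n}f)\lesssim a_N(f),\qquad a_N(\partial_jf)\lesssim Na_N(f).
\end{equation}

\begin{lem}\label{prob}
Let $s\geq0$ and $f^\omega=\sum_kX_kf^{(k)}$, a countable sum with $X_k$ as in \eqref{wiener}. Assume that each $f^{(k)}$ has Fourier support in a ball of a fixed radius, and that $\sum_k\|f^{(k)}\|_{H^s}^2\le1$. Then for all $\varepsilon>0$ and $\beta<\infty$,
\[
\|a_N(f^\omega)\|_{L^\beta_\omega}\lesssim_{\beta,\varepsilon}N^{-s+\varepsilon}.
\]
\end{lem}

\begin{proof}
We may take $\beta$ large. Let $\sigma=(\sum_k|e^{it\Delta}f_N^{(k)}|^2)^{1/2}$. The Marcinkiewicz--Zygmund inequality gives $\|F_N(t,x)\|_{L^\beta_\omega}\lesssim_\beta\sigma(t,x)$. At $t=0$ this bounds the first term of $a_N$.

By Minkowski, Bernstein at unit scale, and Strichartz, $\|\sigma\|_{L^q_tL^r_x}\lesssim N^{-s}$ for all $q\ge2$ and $r\ge4$. So $\|F_N\|_{L^\beta_\omega L^q_tL^r_x}\lesssim N^{-s}$ for all such finite $q,r$. The spacetime Fourier support of $F_N$ lies in $\{|\xi|\le2N,\ |\tau|\le4N^2\}$, so
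\[
\|F_N\|_{L^\infty_{t,x}}\lesssim N^{6/r}\|F_N\|_{L^r_{t,x}},\qquad \|F_N\|_{L^2_tL^\infty_x}\lesssim N^{4/r}\|F_N\|_{L^2_tL^r_x}.
\]
Taking $r$ large bounds the second and third terms.

For bounded $N$ the fourth term is controlled by the third, so let $N$ be large. Write $|F_N|\le N^\varepsilon\sigma+F'$, where $F'=|F_N|\mathbf 1_{|F_N|>N^\varepsilon\sigma}$. Cauchy--Schwarz, and Chebyshev's inequality with a high moment, give $\|F'(t,x)\|_{L^\beta_\omega}\lesssim N^{-2}\sigma(t,x)$. Hence $\|F'\|_{L^\beta_\omega L^2_tL^4_x}\lesssim N^{-2-s}$. This suffices for $F'$, because $\|e^{it\Delta}\phi\|_{L^\infty_tL^4_x}\lesssim N$ uniformly in $\phi$.

For $\sigma$ we use the bilinear Strichartz estimate \cite{B98,KV}:
\[
\|e^{it\Delta}\phi_1\,e^{it\Delta}\phi_2\|_{L^2_{t,x}}\lesssim K^{-1/2}\|\phi_1\|_2\|\phi_2\|_2
\]
if $\phi_1$ has frequencies $\lesssim1$ and $\phi_2$ has frequencies $\sim K\gg1$. The Fourier supports of $f_N^{(k)}$ and $\phi$ are at distance $\sim N$. After a Galilean transformation for each $k$, we therefore get
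\[
\|\sigma\,e^{it\Delta}\phi\|_{L^2_{t,x}}^2=\sum_k\|e^{it\Delta}f_N^{(k)}\,e^{it\Delta}\phi\|_{L^2_{t,x}}^2\lesssim N^{-1-2s}.\qedhere
\]
\end{proof}

Theorem \ref{mor} controls $u$ in $L^{9/2}_{t,x}$, and hence $g$ in the dual Strichartz space $L^{3/2}_{t,x}$. The next lemma turns this into a gain of almost a quarter derivative. It is essential that \eqref{e2} is linear in $\Lambda$.

\begin{lem}\label{gain}
Let $u$ be a smooth solution on $I=[0,t_1]$ with $\int_I\int|u|^{9/2}\le\Lambda$. Let $G=e^{it\Delta}f_N$ with $a_N(f)\le1$. Put $\ell=e^{it\Delta}P_{\le N/8}u(0)$, and let $\mu>0$ satisfy $\|P_{>N/8}u\|_{L^\infty_tL^2_x}\le\mu$. Then, on $I\times\R^4$,
\begin{align}
\|Gu\|_{L^2_{t,x}}&\lesssim N^{-1/2}\big(\|u(0)\|_2+\Lambda^{2/3}\big)+\mu,\label{e1}\\
\|G|u|^2\|_{L^1_tL^2_x}&\lesssim\big(N^{-1/4}\log^2(2N)+\mu^{1/2}\big)\Lambda+\mu^2+N^{-1/2}\|u(0)\|_2\|\ell\|_{L^2_tL^\infty_x}.\label{e2}
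\end{align}
\end{lem}

\begin{proof}
Write $u_{\rm hi}=P_{>N/8}u$ and $u_{\rm lo}=P_{\le N/8}u=\ell+w$, where
\[
w(t)=-i\int_0^te^{i(t-t')\Delta}P_{\le N/8}\,g(t')\,dt',\qquad \|g\|_{L^{3/2}_{t,x}}\le\Lambda^{2/3}.
\]
The definition of $a_N$ gives $\|Gu_{\rm hi}\|_{L^2_{t,x}}\le\mu$ and $\|G\ell\|_{L^2_{t,x}}\lesssim N^{-1/2}\|u(0)\|_2$. Together with the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, which applies since $3/2<2$, it also gives $\|Gw\|_{L^2_{t,x}}\lesssim N^{-1/2}\Lambda^{2/3}$. This proves \eqref{e1}.

For \eqref{e2}, divide $I$ into at most $1+\Lambda\mu^{-3/2}$ intervals on which $\|g\|_{L^{3/2}_{t,x}}\le\mu$. On each of them $\|u_{\rm hi}\|_{L^2_tL^4_x}\lesssim\mu$ by Strichartz. Since $|G|\le1$,
\[
\|G|u_{\rm hi}|^2\|_{L^1_tL^2_x}\le\|u_{\rm hi}\|_{L^2_tL^4_x}^2\lesssim\mu^2+\mu^{1/2}\Lambda .
\]
Next, by considering whether or not $|w|\le|\ell|$, we see that $|u_{\rm lo}|^2\lesssim|\ell|^2+|u_{\rm lo}|^{3/4}|w|^{5/4}$. The term $|\ell|^2$ contributes at most $\|G\ell\|_{L^2_{t,x}}\|\ell\|_{L^2_tL^\infty_x}$, which gives the last term of \eqref{e2}. With $W=|G|^{4/5}$, H\"older's inequality gives
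\[
\big\|G|u_{\rm lo}|^{3/4}|w|^{5/4}\big\|_{L^1_tL^2_x}\le\|u_{\rm lo}\|_{L^{9/2}_{t,x}}^{3/4}\|Ww\|_{L^{3/2}_tL^{15/4}_x}^{5/4}\lesssim\Lambda^{1/6}\|Ww\|_{L^{3/2}_tL^{15/4}_x}^{5/4}.
\]
So it suffices to prove
\begin{equation}\label{Ww}
\|Ww\|_{L^{3/2}_tL^{15/4}_x}\lesssim N^{-1/5}\log(2N)\,\|g\|_{L^{3/2}_{t,x}} .
\end{equation}

On $I$ we have $w=-i\sum_{\tau\in2^\Z}D_\tau(\mathbf 1_Ig)$, where
\[
D_\tau U(t)=\int_{t-2\tau}^{t-\tau}e^{i(t-t')\Delta}P_{\le N/8}U(t')\,dt' .
\]
Let $Q$ be an interval of length $\tau$, let $Q'=Q-[\tau,2\tau]$, and put $\theta=\min(\tau,1/N)$. By Minkowski's inequality,
\begin{align*}
\|D_\tau U\|_{L^\infty_QL^\infty_x}&\lesssim\tau^{-2}\|U\|_{L^1_{Q'}L^1_x},\\
\|D_\tau U\|_{L^2_QL^4_x}&\lesssim\|U\|_{L^1_{Q'}L^2_x},\\
\|G\,D_\tau U\|_{L^2_QL^2_x}&\lesssim\theta^{1/2}\|U\|_{L^1_{Q'}L^2_x}.
\end{align*}
The first bound uses the dispersive estimate, and the second the endpoint Strichartz estimate. The third uses $|G|\le1$ if $\tau\le1/N$, and the last term of $a_N$ otherwise.

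Since $W\le|G|^{3/5}$, the last two bounds and H\"older give
\[
\|WD_\tau U\|_{L^2_QL^{5/2}_x}\lesssim\theta^{3/10}\|U\|_{L^1_{Q'}L^2_x}.
\]
Also, $W$ has norm at most $1$ in both $L^\infty_{t,x}$ and $L^{5/2}_tL^\infty_x$, so $\|W\|_{L^{3/2}_QL^\infty_x}\le\tau^{2/3}\min(1,\tau^{-2/5})$. Apply H\"older in time and sum over a partition of $\R$ into intervals $Q$. We obtain
\begin{align*}
\|WD_\tau U\|_{L^{3/2}_tL^{5/2}_x}&\lesssim\tau^{1/2}\theta^{3/10}\|U\|_{L^{3/2}_tL^2_x},\\
\|WD_\tau U\|_{L^{3/2}_tL^\infty_x}&\lesssim\tau^{-1}\min(1,\tau^{-2/5})\|U\|_{L^{3/2}_tL^1_x}.
\end{align*}
Complex interpolation with weights $2/3$ and $1/3$ gives
\[
\|WD_\tau U\|_{L^{3/2}_tL^{15/4}_x}\lesssim\min(\tau,1/N)^{1/5}\min(1,\tau^{-2/15})\|U\|_{L^{3/2}_{t,x}} .
\]
Summing over $\tau\in2^\Z$ proves \eqref{Ww}.
\end{proof}

\section{Scattering below the energy space}

Fix $0<\delta\le1/8$ and define
\[
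\|f\|_{Z_1}=\sum_NN^{3/4+\delta}a_N(f),\qquad
\|f\|_{Z_2}=\sum_N\Big(N^{1/2}a_N(f)+N\|e^{it\Delta}f_N\|_{L^2_tL^\infty_x}\Big).
\]
Each norm controls $f$ in $L^2\cap\dot B^{1/2}_{2,1}$, and $e^{it\Delta}f$ in $S\cap L^\infty_{t,x}\cap L^2_tL^\infty_x$. By interpolation, each also controls $e^{it\Delta}f$ in $L^6_{t,x}$ and in $C_b(\R;L^4)$. Theorem \ref{main} will follow from a deterministic statement.

\begin{thm}\label{det}
Let $Z\in\{Z_1,Z_2\}$ and $R\ge2$, and suppose $\|f\|_Z+\|h\|_{H^1}\le R$. Then the defocusing cubic NLS on $\R^4$ has a unique solution $u\in C(\R;L^2\cap L^4)$ with $u(0)=f+h$. It satisfies
\[
\sup_t\|u(t)-e^{it\Delta}f\|_{H^1}\le R^{C(\delta)},\qquad \|u\|_{L^6_{t,x}}\le C(R,\delta).
\]
The function $e^{-it\Delta}u(t)-f$ is continuous in $H^1$, and has limits in $H^1$ as $t\to\pm\infty$. Moreover, $u$ is the limit in $L^\infty_tL^2_x$ of the smooth solutions with data $P_{\le n}(f+h)$.
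\end{thm}

\begin{proof}
In Steps 1 and 2 we assume $f,h\in H^\infty$. Then $u$ is smooth and global by Theorem \ref{expo}. By time reversal it suffices to consider $t\ge0$. We write $\lesssim_R$ for an inequality with constant $R^{C(\delta)}$.

\emph{Step 1: the energy bound.} Let $\Lambda\ge2$ be a power of two, to be chosen, and let $N_0=\Lambda^4$. Put
\[
F=e^{it\Delta}P_{>N_0}f\quad\text{if }Z=Z_1,\qquad F=e^{it\Delta}f\quad\text{if }Z=Z_2 .
\]
Let $F_N$ denote the dyadic pieces of this $F$. Set $v=u-F$ and
\[
\cE(t)=\tfrac12\|\nabla v(t)\|_2^2+\tfrac14\|u(t)\|_4^4 .
\]
If $Z=Z_1$, then $\|\nabla P_{\le N_0}f\|_2\lesssim RN_0^{1/4-\delta}$. So in both cases $\cE(0)\lesssim_R\Lambda^{2-8\delta}$. Since $iv_t=-\Delta v+g$ and $F_t=i\Delta F$,
\[
\cE'(t)=\Re\int g\,\overline{F_t}=-\Im\int\nabla g\cdot\nabla\bar F .
\]
As $|\nabla g|\le3|u|^2(|\nabla v|+|\nabla F|)$, on any interval $I=[0,t_1]$ we have
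\begin{equation}\label{inc}
\sup_I\cE\le\cE(0)+3\|\nabla v\|_{L^\infty_tL^2_x}\big\||u|^2\nabla F\big\|_{L^1_tL^2_x}+3\|u\nabla F\|_{L^2_{t,x}}^2 .
\end{equation}

Assume as a bootstrap hypothesis that $\cE\le\Lambda^2$ on $I$. Conservation of mass for $u$ gives $\|v\|_2\lesssim R$. So
\[
\|u\|_{\dot B^{1/2}_{2,1}}^2\lesssim R^2+\|v\|_2\|\nabla v\|_2\lesssim_R\Lambda .
\]
We apply Theorem \ref{mor} to the full solution $u$, so that no error terms arise. This gives
\begin{equation}\label{92}
\int_I\int|u|^{9/2}\lesssim_R\Lambda .
\end{equation}
We claim that, on $I$,
\begin{equation}\label{two}
\sum_N\|u\nabla F_N\|_{L^2_{t,x}}\lesssim_R1,\qquad \sum_N\big\||u|^2\nabla F_N\big\|_{L^1_tL^2_x}\lesssim_R\Lambda^{1-2\delta}.
\end{equation}

Suppose $Z=Z_1$. Only $N\ge N_0$ contribute, and for these $\Lambda\le N^{1/4}$. Hence
\[
\|P_{>N/8}u\|_{L^\infty_tL^2_x}\lesssim_R\Lambda/N+N^{-3/4}\lesssim N^{-3/4}.
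\]
By Bernstein and Strichartz, $\|e^{it\Delta}h_K\|_{L^2_tL^\infty_x}\lesssim\|h\|_{H^1}$ for each dyadic $K\geq1$. So $\|e^{it\Delta}P_{\le N/8}u(0)\|_{L^2_tL^\infty_x}\lesssim R\log(2N)$. By \eqref{mult}, $a_N(\partial_jF(0))\lesssim RN^{1/4-\delta}$. Lemma \ref{gain} and \eqref{92} now give
\[
\|u\nabla F_N\|_{L^2_{t,x}}\lesssim_RN^{-1/4-\delta}\Lambda^{2/3}\le N^{-\delta},\qquad
\big\||u|^2\nabla F_N\big\|_{L^1_tL^2_x}\lesssim_RN^{-\delta}\log^2(2N)\,\Lambda .
\]
Summing over $N\ge\Lambda^4$ proves \eqref{two} in this case.

Suppose $Z=Z_2$. Then $\sum_N\|\nabla F_N\|_{L^2_tL^\infty_x}\lesssim R$, and the first bound in \eqref{two} follows from mass conservation. By Strichartz and \eqref{92}, $\|u\|_{L^3_{t,x}}\lesssim_R\Lambda^{2/3}$. Thus
\[
\|u\|_{L^4_{t,x}}^2\le\|u\|_{L^{9/2}_{t,x}}^{3/2}\|u\|_{L^3_{t,x}}^{1/2}\lesssim_R\Lambda^{2/3}\le\Lambda^{1-2\delta},
\]
which gives the second bound.

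By \eqref{inc} and \eqref{two}, $\sup_I\cE\lesssim_R\Lambda^{2-2\delta}$. Choose $\Lambda\sim R^{C(\delta)}$ so large that this bound, and the bound on $\cE(0)$, are at most $\Lambda^2/2$. By continuity, $\cE\le\Lambda^2$ for all time, and \eqref{two} holds globally. In particular $\sup_t\|u-e^{it\Delta}f\|_{H^1}\lesssim_R1$.

\emph{Step 2: the critical norm.} We have $iv_t+\Delta v=|v|^2v+e$, where $e=|u|^2u-|v|^2v$ satisfies
\[
|\nabla e|\lesssim|u|^2|\nabla F|+|F|(|u|+|v|)|\nabla v| .
\]
By Step 1, on any time interval,
\[
\|\nabla e\|_{L^1_tL^2_x+L^2_tL^{4/3}_x}\lesssim_R\big\||u|^2\nabla F\big\|_{L^1_tL^2_x}+\|F\|_{L^2_tL^\infty_x}.
\]
Given $\varepsilon>0$, we can therefore divide $[0,\infty)$ into $C(R,\delta,\varepsilon)$ intervals on which the left side is at most $\varepsilon$.

On one such interval, let $w$ be the solution of \eqref{nls} that equals $v$ at the left endpoint. By Theorem \ref{expo} and Strichartz, $\|w\|_{L^6_{t,x}}+\|\nabla w\|_{L^3_{t,x}}\le C(R,\delta)$. Subdivide the interval into $C(R,\delta)$ pieces on which this sum is at most a small absolute constant $\eta$. On one piece, let $X=\|\nabla(v-w)\|_S$, and let $X_0$ be the value of $\|\nabla(v-w)\|_2$ at its left endpoint. Estimating the gradient of the cubic terms in $L^{3/2}_{t,x}$, we get
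\[
X\lesssim X_0+(\eta+X)^2X+\varepsilon .
\]
By continuity, $X\lesssim X_0+\varepsilon$ provided that $X_0+\varepsilon$ is small. The number of pieces does not depend on $\varepsilon$. So if $\varepsilon=\varepsilon(R,\delta)$ is small, induction gives $X\le1$ on every piece. Adding up the pieces and the intervals, and recalling that $\|F\|_{L^6_{t,x}}\lesssim R$, we get
\begin{equation}\label{L6}
\|u\|_{L^6_{t,x}}+\|\nabla v\|_{L^3_{t,x}}\le C(R,\delta).
\end{equation}

\emph{Step 3: rough data.} Let $u^n$ be the solution with data $P_{\le n}f+P_{\le n}h$. By \eqref{mult}, Steps 1 and 2 apply uniformly in $n$, with the same $\Lambda$. We have
\[
\big\||u|^2u-|\tilde u|^2\tilde u\big\|_{L^{3/2}_{t,x}}\lesssim\big(\|u\|_{L^6_{t,x}}+\|\tilde u\|_{L^6_{t,x}}\big)^2\|u-\tilde u\|_{L^3_{t,x}} .
\]
So \eqref{L6}, Strichartz and a subdivision of time give
\[
\|u^n-u^{n'}\|_S\le C(R,\delta)\|u^n(0)-u^{n'}(0)\|_2 .
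\]
Hence $u^n$ converges in $S$ to some $u\in C(\R;L^2)$. By \eqref{L6} it also converges in $L^{9/2}_{t,x}$. Thus $u$ solves \eqref{nls}, and $g\in L^{3/2}_{t,x}$. The $H^1$ bound, \eqref{two} and \eqref{L6} pass to the limit, by weak lower semicontinuity and Fatou's lemma.

The local smoothing estimate $\|\nabla F_N\|_{L^2(\R\times B)}\lesssim_BN^{1/2}\|f_N\|_2$ holds for every ball $B$. It shows that $\sum_N\nabla F_N$ converges in $L^2_{\rm loc}$. So $u(t)\in H^1_{\rm loc}$ for almost every $t$, and the chain rule gives
\[
|\nabla g|\le3|u|^2|\nabla v|+3\sum_N|u|^2|\nabla F_N|\ \in\ L^{3/2}_{t,x}+L^1_tL^2_x .
\]
By the dual Strichartz estimates,
\[
e^{-it\Delta}u(t)-f=h-i\int_0^te^{-it'\Delta}g(t')\,dt'
\]
is continuous in $H^1$ and converges in $H^1$ as $t\to\pm\infty$. In particular $u\in C(\R;L^2\cap L^4)$.

\emph{Step 4: uniqueness.} Let $u,\tilde u\in C(I;L^2\cap L^4)$ be solutions on a compact interval $I\ni0$ with the same data. Their nonlinearities lie in $L^2_tL^{4/3}_x$, so $z=u-\tilde u\in S$. The function $V=|u|^2+|\tilde u|^2$ lies in $C(I;L^2)$. By compactness, for any $\varepsilon>0$ we can write $V=V_1+V_2$ with $\|V_1\|_{L^\infty_tL^2_x}\le\varepsilon$ and $V_2$ bounded. On a subinterval $I'$ containing a time at which $z$ vanishes,
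\[
\|z\|_S\lesssim\|V_1z\|_{L^2_tL^{4/3}_x}+\|V_2z\|_{L^1_tL^2_x}\le\big(\varepsilon+|I'|\,\|V_2\|_\infty\big)\|z\|_S .
\]
Taking $\varepsilon$ small and then $|I'|$ small, and iterating, we get $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{det}, it suffices to show that $\|f^\omega\|_{Z_1}$ or $\|f^\omega\|_{Z_2}$ has finite moments of all orders.

(a) Choose $\delta<s-3/4$. Lemma \ref{prob}, applied with $f^{(k)}=\vartheta(D-k)f$, gives $\|f^\omega\|_{Z_1}\in L^\beta_\omega$ for every $\beta<\infty$.

(b) Spitz's randomizations expand each dyadic block of $f$ in a suitable orthonormal basis of spherical harmonics. In the second one, $f$ is first cut into unit pieces in physical space. Each term is then localized to unit frequency cubes, and each resulting piece receives its own random coefficient. By orthogonality, the squared $H^s$ norms of the pieces sum to $O(\|f\|_{H^s}^2)$. So Lemma \ref{prob} applies, and $\sum_NN^{1/2}a_N(f^\omega)\in L^\beta_\omega$.

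For both randomizations, \cite[Corollary 3.5]{Sp} gives
\[
\|e^{it\Delta}f^\omega_N\|_{L^\beta_\omega L^2_tL^r_x}\lesssim N^{-s-3/7+\varepsilon}\|f\|_{H^s}\qquad(N\ge2,\ 3\le r<\infty,\ \varepsilon>0).
\]
Since $s+3/7>1$, Bernstein's inequality with $r$ large gives $\sum_NN\|e^{it\Delta}f^\omega_N\|_{L^2_tL^\infty_x}\in L^\beta_\omega$. Hence $\|f^\omega\|_{Z_2}\in L^\beta_\omega$ for every $\beta<\infty$.
\end{proof}

\end{document}
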